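\documentclass[a4paper]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\title{Maximal graphs of higher codimension with weakly spacelike boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}{Remark}
\newtheorem*{Notation}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\Lap}{\Delta}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\maketitle

\begin{abstract}
We solve the Dirichlet problem for maximal graphs in $\R^{n,m}$, in any codimension, over any bounded open set, and for all continuous boundary data admitting a weakly spacelike extension. The volume maximizer is unique, and it is analytic outside an explicit union of null segments. We deduce a necessary and sufficient condition for classical solvability, and solve the Plateau problem for compact spacelike immersions.
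\end{abstract}

\section{Introduction}

Equip $\R^{n,m}=\R^n_x\oplus\R^m_y$ with the quadratic form $q(x,y)=|x|^2-|y|^2$. Let $\Omega\subset\R^n$ be a bounded open set. A $C^1$ map $u:\Omega\to\R^m$ is \textbf{spacelike} if the operator norm of its derivative satisfies $\norm{Du}<1$, so that $g=I-Du^TDu$ is a Riemannian metric on its graph. A smooth spacelike graph is \textbf{maximal} if its mean curvature is zero. This paper concerns the \textbf{Dirichlet problem}
\begin{equation}\label{Dirichlet}
\sum_{i,j}g^{ij}\partial_i\partial_j u=0\ \text{ in }\Omega,\qquad u=\phi\ \text{ on }\partial\Omega.
\end{equation}
A \textbf{classical solution} is a spacelike solution in $C^\infty(\Omega)\cap C^0(\overline\Omega)$.

Yang Li \cite{Li} solved (\ref{Dirichlet}) in all codimensions when $\partial\Omega$ and $\phi$ are smooth and $\phi$ is \textbf{acausal}, meaning that it strictly decreases Euclidean distances. He also showed that the solution is unique and maximizes volume among smooth spacelike graphs. We remove the smoothness and the acausality, and keep only the assumption that there is a competitor.

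Call a map \textbf{weakly spacelike} if it is locally $1$-Lipschitz in $\Omega$. Let $\C(\phi)$ be the set of weakly spacelike $v\in C^0(\overline\Omega,\R^m)$ which equal $\phi$ on $\partial\Omega$, and put
\[
\Vol(v)=\int_\Omega\sqrt{\det(I-Dv^TDv)}\,dx.
\]
A \textbf{null segment} of $v$ is a segment $[a,b]$ with $a\ne b$, $(a,b)\subset\Omega$ and $|v(a)-v(b)|=|a-b|$. On such a segment $v$ is affine.

The boundary data may force some null segments. Fix $\psi\in\C(\phi)$, let $S_0=\partial\Omega$, and obtain $S_{j+1}$ from $S_j$ by adding all null segments of $\psi$ with both endpoints in $S_j$. By induction all members of $\C(\phi)$ agree on $S_j$. Hence $S_j$ depends only on $\phi$, and so does the \textbf{singular set}
\[
K=\Omega\cap S_{\min(n,m)}.
\]

\begin{thm}\label{Main}
Let $\Omega\subset\R^n$ be any bounded open set, and suppose $\C(\phi)\neq\emptyset$.
\begin{enumerate}
\item The volume has exactly one maximizer $u$ in $\C(\phi)$.
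\item The set $K$ is closed in $\Omega$, and $u$ is a real analytic maximal graph over $\Omega\setminus K$. Moreover $K$ is exactly the set of points of $\Omega$ at which all members of $\C(\phi)$ agree.
\item If $u'$ is the maximizer for other data $\phi'$, and $\delta=\max_{\partial\Omega}|\phi-\phi'|$, then $|u-u'|^2\leq\delta^2+2\delta\operatorname{diam}\Omega$.
\end{enumerate}
\end{thm}

\begin{cor}\label{Classical}
For any bounded open set $\Omega$, the following are equivalent.
\begin{enumerate}
\item The Dirichlet problem (\ref{Dirichlet}) has a classical solution.
\item Some member of $\C(\phi)$ is spacelike in $\Omega$.
\item $\C(\phi)\neq\emptyset$, and $|\phi(a)-\phi(b)|<|a-b|$ whenever $a,b\in\partial\Omega$ are distinct and $(a,b)\subset\Omega$.
\end{enumerate}
The classical solution is then unique, and it is the volume maximizer.
\end{cor}

By Kirszbraun's extension theorem, $\C(\phi)\ne\emptyset$ whenever $\phi$ is $1$-Lipschitz. Thus the corollary covers all acausal data, with no regularity assumption on $\partial\Omega$ or $\phi$. It also covers data which are not acausal, as must be expected on nonconvex domains: the helicoid $u=\arg x$ over an almost complete sector of $\{2<|x|<3\}$ has timelike separated boundary points.

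Regularity at the boundary is decided by a local condition.

\begin{thm}\label{Boundary}
Suppose that near $z_0\in\partial\Omega$ the set $\Omega$ is one side of a $C^{k,\alpha}$ hypersurface, on which $\phi$ is $C^{k,\alpha}$, where $k\geq2$ and $0<\alpha<1$. Then the maximizer $u$ is $C^{k,\alpha}$ and spacelike up to the boundary near $z_0$ if and only if the tangential derivative satisfies $\norm{D\phi(z_0)}<1$ and no null segment of $u$ ends at $z_0$.
\end{thm}

The proofs also work for domains which are only immersed in $\R^n$. This allows us to drop the graphical hypothesis.

\begin{thm}\label{Plateau}
Let $N$ be a compact connected $n$-manifold with nonempty boundary, and $F:N\to\R^{n,m}$ a smooth spacelike immersion. Among the immersions smoothly homotopic to $F$ through spacelike immersions which agree with $F$ on $\partial N$, there is a maximal one. It is unique up to diffeomorphisms of $N$ fixing $\partial N$, and it has the largest volume in this class.
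\end{thm}

For $m=1$, the existence, uniqueness and regularity theory is due to Bartnik and Simon \cite{BS}. They also allow a bounded prescribed mean curvature, which we do not consider; see \cite{DM} for recent results on unbounded curvature. For $m\geq2$, Thorpe \cite{Thorpe} treated small data, and Lambert and Lotay \cite{LL} proved a parabolic version of Li's theorem, again for smooth acausal data. As far as we know, \cite{Li} has remained the most general existence theorem for (\ref{Dirichlet}) in higher codimension. Plateau problems in pseudo-hyperbolic space are solved in \cite{LTW,SST}.

Theorem \ref{Main} is the higher codimension counterpart of the Bartnik--Simon theorem, but there are three differences.
\begin{itemize}
\item The volume is no longer a concave functional, and graphs cannot be ordered. The usual proofs of uniqueness are therefore unavailable.
\item The \textbf{anti-peeling theorem} of \cite{BS} says that a null segment of the maximizer continues until it reaches $\partial\Omega$. This is false in higher codimension (Example \ref{simplex}). What survives is that every singular point is interior to \emph{some} null segment, and this is why $K$ is defined by iteration.
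\item For $m=1$ the comparison principle gives $|u-u'|\leq\delta$. In higher codimension the rate $\sqrt\delta$ in Theorem \ref{Main} is optimal (Example \ref{sqrt}).
\end{itemize}

Our strategy is to single out the graphs which are, at each point, either maximal or null in some direction. We show that they are strict volume maximizers, and that uniform limits of maximal graphs are of this kind. Several ingredients come from earlier work. The volume comparison through normal graphs, the shape of the boundary barrier and the use of Krylov's estimate are adapted from \cite{Li}, whose barriers go back to \cite{BS}. Two-point maximum principles are used for uniqueness in \cite{LTW,SST}. The use of $q$ as a cutoff goes back to \cite{CY}, and Lemma \ref{superharmonic} is the stationary form of a computation in \cite{LL}.

\begin{rmk}
Maximal submanifolds of $\R^{3,3}$ and $\R^{3,19}$ arise from coassociative fibrations of $G_2$ manifolds \cite{Baraglia,Donaldson}. There the natural starting point is a spacelike immersion, which is the only hypothesis of Theorem \ref{Plateau}.
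\end{rmk}

\begin{Notation}
We write $\langle\,,\rangle$ for the bilinear form of $q$, and $X=X_u=(x,u(x))$ for the position vector of a graph. On a spacelike graph, $\nabla$ and $\Lap$ are the intrinsic gradient and Laplacian, $A$ is the second fundamental form, and $|\nu|^2=-q(\nu)$ for normal vectors $\nu$. On a maximal graph all components of $X$ are harmonic. Thus $\Lap=\sum g^{ij}\partial_i\partial_j$, and $\Lap q(X-P)=2n$ for any fixed $P\in\R^{n,m}$.
\end{Notation}

\section{Uniqueness of weakly maximal graphs}

With Theorem \ref{Plateau} in mind, we work in a slightly more general setting. Let $\pi:M\to\R^n$ be a local diffeomorphism, give $M$ the induced flat metric, and let $\Omega\subset M$ be open and relatively compact. In formulas we write $x$ for $\pi(x)$. A segment means a geodesic, so two points are joined by at most one segment. A ball means a set which $\pi$ maps diffeomorphically to a Euclidean ball. We read $\operatorname{diam}\Omega$ as $\operatorname{diam}\pi(\Omega)$. We prove Theorems \ref{Main} and \ref{Boundary} in this generality, but the reader may take $M=\R^n$.

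A weakly spacelike $u\in C^0(\overline\Omega,\R^m)$ is called \textbf{weakly maximal} if every $x\in\Omega$ satisfies one of two mutually exclusive conditions:
\begin{itemize}
\item $u$ is a smooth maximal graph near $x$;
\item $x$ is an interior point of a null segment of $u$.
\end{itemize}
The points of the second kind form a set $K_u$, which is closed in $\Omega$. The goal of this section is the following.

\begin{thm}\label{Uniqueness}(\textbf{Uniqueness})
If $u\in\C(\phi)$ is weakly maximal, then $\Vol(v)<\Vol(u)$ for every other $v\in\C(\phi)$. In particular $\C(\phi)$ has at most one weakly maximal member.
\end{thm}

We use two elementary facts repeatedly. First, along a null segment $q(X-P)$ is affine for every $P$, whereas $|x|^2$ and $|u|^2$ are strictly convex. Second, orthogonal projection to a spacelike $n$-plane does not decrease $q$, because the orthogonal complement is negative definite.

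\subsection{The two-point function}

Let $\V$ be the open set of pairs $(x,x')$ joined by a segment $[x,x']\subset\Omega$, allowing $x=x'$. For weakly spacelike $u,v\in C^0(\overline\Omega,\R^m)$, define on $\V$
\[
G(x,x')=-q\big(X_u(x)-X_v(x')\big)=|u(x)-v(x')|^2-|x-x'|^2.
\]
Put $\delta=\max_{\partial\Omega}|u-v|$ and $\omega=\delta^2+2\delta\operatorname{diam}\Omega$. Restricting $G$ to $\V$ is what makes acausality unnecessary.

\begin{lem}\label{proper}
If $G(x,x')>0$, then $u\neq v$ at every point of $[x,x']$. For each $c>\omega$, the set $\{G\geq c\}\subset\V$ is compact.
\end{lem}

\begin{proof}
Let $z\in[x,x']$ and $t=|u(z)-v(z)|$. Then $|u(x)-v(x')|\leq|x-x'|+t$, so $G(x,x')\leq t^2+2t\operatorname{diam}\Omega$. This gives the first claim. If $G\geq c>\omega$, it also shows that $[x,x']$ lies in $\{|u-v|\geq\delta'\}$ for some $\delta'>\delta$ depending only on $c$. That set is compact in $\Omega$, and the segments contained in it form a compact family.
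\end{proof}

\begin{prop}\label{comparison}(\textbf{Comparison principle})
Let $u$ be weakly maximal.
\begin{enumerate}
\item If $v=u$ on $\partial\Omega$, then $v=u$ on $K_u$.
\item If $v$ is also weakly maximal, then $|u-v|^2\leq\omega$ in $\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
For the first claim, suppose $G>0$ somewhere on $\V\cap(K_u\times\Omega)$. By Lemma \ref{proper}, for small $\epsilon>0$ the function $G+\epsilon|x|^2$ attains its maximum over this set. But we may move $x$ both ways along a null segment, staying in $K_u$, and the function is strictly convex along it. This contradiction shows $G(x,x)\leq0$ for $x\in K_u$.

For the second claim, suppose $\sup G>\omega$. Then $G+\epsilon(|x|^2+|x'|^2)$ attains its maximum over $\V$ for small $\epsilon>0$. At a maximum, $x\notin K_u$ and $x'\notin K_v$ by the same argument. The orthogonal projection between the two tangent planes has singular values at least $1$. Hence these planes have orthonormal bases $a_i$ and $b_i$ with $\langle a_i,b_i\rangle\geq1$. Move the two points simultaneously along geodesics of the graphs with velocities $a_i$ and $b_i$. Summed over $i$, the accelerations are the mean curvature vectors, which vanish. So the second derivatives of $G$ add up to
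\[
-2\sum_iq(a_i-b_i)=4\sum_i(\langle a_i,b_i\rangle-1)\geq0.
\]
The remaining term contributes a positive amount, since $\Lap|x|^2=2\sum g^{ii}>0$ on both graphs. This is impossible at a maximum.
\end{proof}

\subsection{Volume comparison}

\begin{proof}[Proof of Theorem \ref{Uniqueness}]
Let $U=\{u\neq v\}$, a nonempty open subset of $\Omega$. By Proposition \ref{comparison}, $u$ is smooth and maximal on $U$. Since $Du=Dv$ almost everywhere outside $U$, it suffices to compare the volumes over $U$. Here $\omega=0$.

\textbf{Step 1: the normal field.} We claim that for each $x\in U$ there is exactly one $x'=f(x)$ such that $(x,x')\in\V$ and $X_v(x')-X_u(x)$ is normal to the graph of $u$ at $x$. We also claim that $f$ is locally Lipschitz.

Normality is the case $t=1$ of the equation
\begin{equation}\label{fixedpoint}
x'=x+t\,Du(x)^T\big(v(x')-u(x)\big).
\end{equation}
Let $Z$ be the set of its solutions $(x,t,x')$ with $x\in U$, $0\leq t\leq1$ and $(x,x')\in\V$. At a solution put $\lambda=\norm{Du(x)}<1$ and $h=|v(x')-u(x)|$. Then $|x'-x|\leq\lambda h$, so $|v(x)-u(x)|\leq2h$, and
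\begin{equation}\label{Gpositive}
G(x,x')\geq(1-\lambda^2)h^2\geq\tfrac14(1-\lambda^2)|v(x)-u(x)|^2>0.
\end{equation}
By Lemma \ref{proper}, the projection $Z\to U\times[0,1]$ is proper. The right side of (\ref{fixedpoint}) is locally a contraction in $x'$, and it is smooth in $(x,t)$. By the contraction principle, the projection is a local homeomorphism with Lipschitz local inverses. It is therefore a covering. Over $t=0$ the only solution is $x'=x$, so there is a single sheet. This proves the claim.

Put $\nu=X_v\circ f-X_u$. Define the symmetric endomorphism $A_\nu$ by $\langle A_\nu a,b\rangle=\langle A(a,b),\nu\rangle$, and let $E=\{x\in U:I-A_\nu\geq0\}$.

\textbf{Step 2: $f(E)$ contains $U$.} Fix $x'\in U$. Since $G(x',x')>0$, Lemma \ref{proper} shows that $G(\cdot,x')$ attains a positive maximum at some $x\in U$. The first derivative test says that $x'=f(x)$. The Hessian of $-G(\cdot,x')$ on the graph of $u$ at this point is $2(I-A_\nu)$, so $x\in E$.

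\textbf{Step 3: the Jacobian.} Let $E'$ be the set of $x\in E$ such that $f$ is differentiable at $x$ with $\det Df\ne0$, and $v$ is differentiable at $f(x)$. By Rademacher's theorem and the area formula, $f(E')$ contains almost all of $U$. At a point of $E'$, take an orthonormal tangent frame $e_i$ of the graph of $u$. Then
\[
d(X_v\circ f)(e_i)=(I-A_\nu)e_i+\nabla^\perp_{e_i}\nu.
\]
The Gram matrix $Q$ of these vectors is nonnegative, because $v$ is weakly spacelike. Also $Q=(I-A_\nu)^2-Q^\perp$, where $Q^\perp_{ij}=-\langle\nabla^\perp_{e_i}\nu,\nabla^\perp_{e_j}\nu\rangle$ is nonnegative. Since $A_\nu$ is traceless and $I-A_\nu\geq0$, the arithmetic-geometric mean inequality gives
\[
\sqrt{\det Q}\leq\det(I-A_\nu)\leq1.
\]
By the area formula,
\[
\Vol(v|_U)\leq\int_{E'}\sqrt{\det Q}\,\sqrt{\det g}\,dx\leq\Vol(u|_U).
\]

Suppose equality holds. Then $E'$ has full measure in $U$ and $\det Q=1$ almost everywhere. This forces $A_\nu=0$, and then $Q^\perp=0$. So the locally Lipschitz map $\nu$ is constant on each component of $U$. On such a component, $G(x,f(x))=|\nu|^2$ is a constant, which is positive by (\ref{Gpositive}). By Lemma \ref{proper}, the component lies in a compact subset of $U$, so it is itself compact. Its image under $\pi$ is then open and compact in $\R^n$, which is absurd.
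\end{proof}

\subsection{The singular set}

The next lemma is well known; see for instance \cite{Ciosmak}.

\begin{lem}\label{hull}
Let $u$ be $1$-Lipschitz on a convex set. If $u$ preserves the distances between points $x_1,\dots,x_l$ of this set, then it is an affine isometry on their convex hull.
\end{lem}

\begin{proof}
Put $P_i=X(x_i)$. By polarization, $q$ vanishes on the span of the differences $P_i-P_j$. Let $P=\sum s_iP_i=(x,y)$ be a convex combination, and write $X(x)=P+(0,w)$. Then $0\leq\sum s_i\,q(X(x)-P_i)=-|w|^2$. So $P$ lies on the graph.
\end{proof}

\begin{prop}\label{singular}
If $u\in\C(\phi)$ is weakly maximal, then $K_u=K$. This is the set of points of $\Omega$ where all members of $\C(\phi)$ agree.
\end{prop}

\begin{proof}
All members agree on $K_u$ by Proposition \ref{comparison}. Near any other point of $\Omega$ we can perturb $u$ within $\C(\phi)$. So $K_u$ is the set of agreement, and in particular $K\subset K_u$.

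For $x\in\Omega$, let $L_x$ consist of $0$ and all $\xi\in\R^n$ such that $[x-t\xi,x+t\xi]$ is a null segment for some $t>0$. Thus $x\in K_u$ if and only if $L_x\neq\{0\}$. Suppose that $[x-\xi,x+\xi]$ and $[x,x']$ are null segments inside a ball in $\Omega$. Write $X(x\pm\xi)=X(x)\pm V$. Then
\[
0\leq q\big(X(x')-X(x\pm\xi)\big)=\mp2\langle X(x')-X(x),V\rangle
\]
for both signs, so both sides vanish. By Lemma \ref{hull}, $u$ is an isometry on the triangle with vertices $x\pm\xi$ and $x'$. This has two consequences.
\begin{itemize}
\item Given small $\xi_1,\dots,\xi_l\in L_x$, the map $u$ preserves distances between the points $x\pm\xi_i$. By Lemma \ref{hull}, $L_x$ is a linear subspace of dimension at most $\min(n,m)$.
\item We have $L_x\subset L_z$ for all $z\in(x,x')$. Applying this in both directions, $L_z$ is locally constant, hence constant, along the interior of any null segment.
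\end{itemize}

Now let $x\in K_u$ and $0\neq\xi\in L_x$. Extend the null segment through $x$ in the direction $\xi$ as far as possible. Suppose an endpoint $a$ lies in $\Omega$. Then $a\in K_u$, because $K_u$ is closed. Moreover $L_a\subset L_x$, while $\xi\notin L_a$ by maximality. Thus each endpoint lies either on $\partial\Omega$, or in $K_u$ with $\dim L_a<\dim L_x$. By induction, $x\in S_j$ for $j=\dim L_x$. Hence $K_u\subset K$.
\end{proof}

\section{Gradient estimates and barrier construction}

\subsection{Interior gradient estimate}

\begin{lem}\label{superharmonic}
Let $u$ be a maximal graph, let $e\in\R^m$ be a unit vector, and put $h=e\cdot u$ and $W=1+|\nabla h|^2$. Then $W^{-1/(2n)}$ is superharmonic.
\end{lem}

\begin{proof}
Let $\nu$ be the normal part of $(0,e)$. Then $|\nu|^2=W$ and $\nabla^2h=-\langle A,\nu\rangle$. In an orthonormal frame,
\[
\tfrac12\nabla_jW=\nabla^2h(\nabla h,e_j)=-\langle A(\nabla h,e_j),\nu\rangle.
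\]
We estimate this in two ways. The Gauss equation gives $\Ric(\nabla h,\nabla h)=\sum_j|A(\nabla h,e_j)|^2$, so
\[
\tfrac14|\nabla W|^2\leq W\Ric(\nabla h,\nabla h).
\]
Since $\nabla^2h$ is traceless, the square of each eigenvalue is at most $\frac{n-1}{n}|\nabla^2h|^2$, so
\[
\tfrac14|\nabla W|^2\leq\tfrac{n}{n+1}W|\nabla^2h|^2.
\]
Bochner's formula now yields
\[
\Lap W=2|\nabla^2h|^2+2\Ric(\nabla h,\nabla h)\geq\Big(1+\frac1{2n}\Big)\frac{|\nabla W|^2}{W},
\]
which is the assertion.
\end{proof}

\begin{prop}\label{interior}(\textbf{Interior gradient estimate})
Let $u$ be weakly maximal on $\Omega$. Let $\ell$ be an affine function on $\R^{n,m}$, let $\epsilon>0$, and suppose that
\[
\eta=\ell(X)-q(X)+\epsilon|u|^2
\]
is negative on $\partial\Omega$. Then $\{\eta\geq0\}$ is disjoint from $K_u$, and wherever $\eta>0$,
\[
\frac1{1-\norm{Du}^2}\leq\Big(1+\frac n\epsilon\Big)\Big(\frac{\max\eta}{\eta}\Big)^{2n}.
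\]
\end{prop}

\begin{proof}
The set $\{\eta\geq0\}$ is compact in $\Omega$. If it met $K_u$, then $\eta$ would attain its maximum over $K_u$. This is impossible, because $\eta$ is strictly convex along null segments.

Take $W$ as in Lemma \ref{superharmonic}, and let $c>0$ be the maximum of $\eta W^{1/(2n)}$ on $\{\eta\geq0\}$. At a maximum point, $\eta-cW^{-1/(2n)}$ has a local maximum, so there
\[
0\geq c\,\Lap W^{-1/(2n)}\geq\Lap\eta=-2n+2\epsilon|\nabla u|^2\geq-2n+2\epsilon(W-1).
\]
Thus $W\leq1+n/\epsilon$ at that point, and $c^{2n}\leq(1+n/\epsilon)(\max\eta)^{2n}$. Finally, at any given point the maximum of $W$ over unit vectors $e$ is $(1-\norm{Du}^2)^{-1}$.
\end{proof}

Higher derivatives are controlled by a standard argument; compare \cite{JX}.

\begin{lem}\label{higher}
If $u$ is maximal on a ball $B_r$ and $\norm{Du}\leq\lambda<1$, then $|D^ku|\leq C(n,m,\lambda,k)\,r^{1-k}$ on $B_{r/2}$ for all $k\geq2$.
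\end{lem}

\begin{proof}
Shrinking $r$ slightly, we may assume $u$ is smooth on $\overline B_r$. On a maximal submanifold of $\R^{n,m}$ the Simons inequality reads $\Lap|A|^2\geq\frac2m|A|^4$; see \cite{Ishihara,JX}. Put $\zeta=r^2-|x|^2$, with the origin at the centre. At a positive maximum of $\zeta^2|A|^2$ we obtain
\[
\tfrac2m\zeta^2|A|^2\leq6|\nabla\zeta|^2-2\zeta\Lap\zeta\leq Cr^2.
\]
Since $A(\partial_i,\partial_j)=(0,\partial_i\partial_ju)^\perp$ and $|(0,y)^\perp|\geq|y|$, this bounds $|D^2u|$ by $C/r$ on $B_{3r/4}$. Schauder estimates for (\ref{Dirichlet}) give the rest.
\end{proof}

\subsection{Limits of maximal graphs}

The following result replaces the anti-peeling theorem.

\begin{prop}\label{limits}
Let $B$ be a ball, and let $u_k\in C^0(\overline B,\R^m)$ be smooth maximal graphs over $B$ converging uniformly to $u$. Then $u$ is weakly maximal.
\end{prop}

\begin{proof}
The limit is $1$-Lipschitz. Fix a point of $B$, and translate so that it is $0$ and $u(0)=0$. Then $q(X)\geq0$ on $\overline B$. Consider the compact, possibly empty, set
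\[
Z=\{X(z):z\in\partial B,\ q(X(z))=0\}\subset\R^{n,m}\setminus\{0\}.
\]

Suppose first that $0$ lies in the convex hull of $Z$, say $0=\sum t_iV_i$ with $t_i>0$ and $V_i\in Z$. We have $-2\langle V_i,V_j\rangle=q(V_i-V_j)\geq0$, while $\sum t_it_j\langle V_i,V_j\rangle=0$. So $q(V_i-V_j)=0$ for all $i,j$. By Lemma \ref{hull}, $u$ is an isometry on a convex set of positive dimension which has $0$ in its relative interior. Hence $0$ is interior to a null segment.

Otherwise, there is a linear function $\ell$ on $\R^{n,m}$ which is negative on $Z$. For small $t>0$ we have $t\ell(X)-q(X)<0$ on $\partial B$: near $Z$ the first term is negative, and elsewhere $q(X)$ has a positive lower bound. So for small $\epsilon>0$,
\[
\eta=\epsilon+t\ell(X)-q(X)+\epsilon|u|^2
\]
is negative on $\partial B$ and positive at $0$. The corresponding functions for $u_k$ converge uniformly to $\eta$. Proposition \ref{interior} then gives $\norm{Du_k}\leq\lambda<1$ on a fixed neighbourhood of $0$, for large $k$. By Lemma \ref{higher}, $u$ is a smooth maximal graph near $0$.
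\end{proof}

\subsection{Boundary gradient estimate}

In this subsection and the next, $u\in\C(\phi)$ is weakly maximal and $z_0\in\partial\Omega$. We assume that $\Omega$ is one side of a $C^2$ hypersurface near $z_0$, that $\phi$ is $C^2$ there with $\norm{D\phi(z_0)}<1$, and that no null segment of $u$ ends at $z_0$.

\begin{prop}\label{barrier}(\textbf{Boundary gradient estimate})
There is $\lambda_1<1$ such that $|u(x)-\phi(z)|\leq\lambda_1|x-z|$ for all $x\in\overline\Omega$ and $z\in\partial\Omega$ sufficiently close to $z_0$.
\end{prop}

\begin{proof}
\textbf{Step 1: localization.} Choose a small ball $B$ centred at $z_0$ such that $\phi$ is $\lambda$-Lipschitz on $\partial\Omega\cap\overline B$, with $\lambda<1$. Put $U=\Omega\cap B$. Let $x,x'\in\overline U$. If $[x,x']$ meets $\partial\Omega$, first at $z$ and last at $z'$, then
\[
|u(x)-u(x')|\leq|x-z|+\lambda|z-z'|+|z'-x'|.
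\]
It follows that $u$ is $1$-Lipschitz on $\overline U$. It also follows that $|u(x')-\phi(z_0)|<|x'-z_0|$ for $x'\neq z_0$, since equality would make $[z_0,x']$ a null segment. By compactness of $\overline U\cap\partial B$, we may increase $\lambda<1$ so that
\begin{equation}\label{strict}
|u(x)-\phi(z)|\leq\lambda|x-z|\qquad\text{for all }x\in\partial U
\end{equation}
and all $z\in\partial\Omega$ near $z_0$. Fix such a $z$, and translate so that $z=0$ and $\phi(z)=0$. All constants below are uniform in $z$.

\textbf{Step 2: the barrier.} Let $p=2n+2$. For a small $\sigma>0$, put $\theta=\sqrt{1-\sigma}$ and $\kappa=1-(n+1)\sigma$, so that $\kappa<\theta$. Given a unit vector $b\in\R^m$, let $a\in\R^n$ be the inward pointing unit vector whose part tangent to $\partial\Omega$ at $0$ is $(\theta/\kappa)D\phi(0)^Tb$. For small $\sigma$ this part has length at most $(1+\lambda)/2$, so $a$ is uniformly transverse to $\partial\Omega$. The function $\kappa a\cdot x-\theta b\cdot\phi$ on $\partial\Omega$ vanishes at $0$ together with its derivative. Since $\partial B$ stays away from $0$, we get
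\[
|\kappa a\cdot x-\theta b\cdot u|\leq C_0|x|^2\quad\text{on }\partial U,
\]
with $C_0$ independent of $b$ and $\sigma$.

For small $\epsilon>0$ the point $\xi=-\epsilon a$ lies in $B\setminus\overline U$. Put
\[
\zeta=-\epsilon\theta b,\qquad r=|x-\xi|,\qquad\rho=r^2-|u-\zeta|^2,\qquad\tau=\sigma\epsilon^{2-p}.
\]
Write $r^p=\epsilon^p+p\epsilon^{p-1}a\cdot x+R(x)$. By convexity and Taylor's theorem, $0\leq R\leq C(\epsilon)|x|^2$ on $\overline U$. Expanding,
\begin{equation}\label{expansion}
\rho-\tau r^p=q(X)+2\epsilon(\kappa a\cdot x-\theta b\cdot u)-\tau R.
\end{equation}
By (\ref{strict}), $q(X)\geq(1-\lambda^2)|x|^2$ on $\partial U$. We fix first $\epsilon$ and then $\sigma$ so small that (\ref{expansion}) is nonnegative on $\partial U$ for every $b$.

\textbf{Step 3: $\rho\geq\tau r^p$ in $U$.} The segment from $x\in U$ to $\xi$ meets $\partial U$ at some point $x'$, where $\rho>0$. Hence
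\[
|u(x)-\zeta|\leq|x-x'|+|u(x')-\zeta|<|x-x'|+|x'-\xi|=|x-\xi|,
\]
and $\rho>0$ on $\overline U$. Suppose that the minimum $\mu>0$ of $\rho/r^p$ is less than $\tau$. Then $\rho-\mu r^p$ attains its minimum value $0$ at a point of $U$. This point is not in $K_u$, because the function is strictly concave along null segments.

At this point, with $e=(x-\xi)/r$, the first derivative test gives
\[
\Big(r-\frac{p\rho}{2r}\Big)e=Du^T(u-\zeta).
\]
Since $|u-\zeta|\leq r$, it follows that $|Du(e)|\geq|1-p\rho/(2r^2)|$. Therefore
\[
g(e,e)\leq\frac{p\rho}{r^2},\qquad|\nabla r|^2\geq\frac1{g(e,e)}\geq\frac{r^2}{p\rho}.
\]
Also $\Lap r\geq0$, because $r$ is a convex function of $x$. The second derivative test now gives the contradiction
\[
0\leq\Lap(\rho-\mu r^p)\leq2n-p(p-1)\frac{\rho}{r^2}|\nabla r|^2\leq2n-(p-1)=-1.
\]

So (\ref{expansion}) is nonnegative on $\overline U$ for every $b$. Taking $b$ in the direction of $u(x)$,
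\[
|u(x)|\leq\frac\kappa\theta|x|+\frac{|x|^2}{2\epsilon\theta}.
\]
Since $\kappa/\theta<1$, the proposition follows.
\end{proof}

\subsection{Uniform ellipticity}

\begin{prop}\label{elliptic}(\textbf{Uniform ellipticity})
Some neighbourhood of $z_0$ is disjoint from $K_u$, and in it $\norm{Du}\leq\lambda_*$ for a constant $\lambda_*<1$.
\end{prop}

\begin{proof}
Put $\lambda_2=(1+\lambda_1)/2$ and $\Lambda=4/(1-\lambda_1)$. Take $x_0\in\Omega$ close to $z_0$, let $d=\dist(x_0,\partial\Omega)$, and let $U'=\Omega\cap B_{\Lambda d}(x_0)$. On $\partial U'$ we have $|x-x_0|\geq d$ and
\[
|u(x)-u(x_0)|\leq\lambda_2|x-x_0|.
\]
For $x\in\partial\Omega$ this is Proposition \ref{barrier}. For $|x-x_0|=\Lambda d$, pass through a boundary point nearest to $x_0$ to get the bound $d+\lambda_1(\Lambda+1)d\leq\lambda_2\Lambda d$.

Choose $\epsilon>0$ with $(1+\epsilon)\lambda_2^2\leq1-2\epsilon$, and put
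\[
\eta=\epsilon d^2-|x-x_0|^2+(1+\epsilon)|u-u(x_0)|^2.
\]
Then $\eta<0$ on $\partial U'$ and $\eta(x_0)=\epsilon d^2$. Since $u$ is $1$-Lipschitz on $U'$, we have $\eta\leq\epsilon(1+\Lambda^2)d^2$ there. Proposition \ref{interior}, applied on $U'$, shows that $x_0\notin K_u$ and bounds $\norm{Du(x_0)}$ away from $1$ independently of $x_0$.
\end{proof}

\section{Existence and regularity of the solution}

\subsection{Direct method and existence theorem}

The volume is not concave, but it is an infimum of null Lagrangians. These are the calibrations of Mealy \cite{Mealy}.

\begin{lem}\label{usc}
If weakly spacelike maps $u_k$ converge uniformly to $u$ on $\Omega$, then $\limsup\Vol(u_k)\leq\Vol(u)$.
\end{lem}

\begin{proof}
For $m\times n$ matrices with $\norm a<1$ and $\norm b\leq1$, put
\[
J(b)=\sqrt{\det(I-b^Tb)},\qquad J_a(b)=\frac{\det(I-a^Tb)}{J(a)}>0.
\]
Orthogonal projection from the graph of $b$ to the graph of $a$ does not decrease $q$. In matrix form this says
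\[
(I-b^Ta)(I-a^Ta)^{-1}(I-a^Tb)\geq I-b^Tb.
\]
Taking determinants gives $J_a(b)\geq J(b)$. The singular value decomposition shows that $J_{tb}(b)\to J(b)$ as $t\uparrow1$. So for a dense sequence $a_i$, the functions $J^l=\min_{i\leq l}J_{a_i}$ decrease pointwise to $J$.

Fix $l$, and partition $\Omega$ into measurable sets $E_i$ on which $J^l(Du)=J_{a_i}(Du)$. Each $J_a(b)$ is an affine combination of minors of $b$. Minors of the derivative are weak-$*$ continuous under weak-$*$ convergence in $W^{1,\infty}$; see \cite[Chapter 8]{Dacorogna}. Hence
\[
\limsup_k\Vol(u_k)\leq\lim_k\sum_i\int_{E_i}J_{a_i}(Du_k)=\int_\Omega J^l(Du).
\]
Now let $l\to\infty$.
\end{proof}

We need Li's theorem only in the following special case.

\begin{thm}[\cite{Li}]\label{Li}
Let $B\subset\R^n$ be a ball, and let $\phi:\partial B\to\R^m$ be smooth, with Lipschitz constant less than $1$ for the Euclidean distance. Then (\ref{Dirichlet}) has a spacelike solution in $C^\infty(\overline B)$.
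\end{thm}

\begin{thm}\label{Existence}(\textbf{Existence})
If $\C(\phi)\neq\emptyset$, then $\C(\phi)$ has a weakly maximal member.
\end{thm}

\begin{proof}
Fix $\psi\in\C(\phi)$. Every $v\in\C(\phi)$ satisfies $|v-\psi|\leq2\dist(\cdot,\partial\Omega)$. Together with the interior Lipschitz bound, this shows that $\C(\phi)$ is compact in $C^0(\overline\Omega)$. By Lemma \ref{usc} there is a volume maximizer $u\in\C(\phi)$.

Let $B$ be a ball with $\overline B\subset\Omega$. Mollifying $u$ and multiplying by $1-1/k$, we get smooth maps $\phi_k$ on $\partial B$, with Lipschitz constants less than $1$, which converge uniformly to $u$. Let $u_k$ be the solutions given by Theorem \ref{Li}. They are $1$-Lipschitz, so a subsequence converges uniformly to a map $\bar u$ with $\bar u=u$ on $\partial B$. By Proposition \ref{limits}, $\bar u$ is weakly maximal on $B$.

Replacing $u$ by $\bar u$ in $B$ gives a member of $\C(\phi)$. By Theorem \ref{Uniqueness} on $B$, it has strictly larger volume than $u$ unless $\bar u=u$. So $u$ is weakly maximal on every such ball, and hence on $\Omega$.
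\end{proof}

\begin{proof}[Proof of Theorem \ref{Main} and Corollary \ref{Classical}]
By Theorems \ref{Existence} and \ref{Uniqueness}, the maximizer exists, is unique, and is the only weakly maximal member of $\C(\phi)$. Part 2 follows from Proposition \ref{singular}, together with the analyticity of smooth solutions of analytic elliptic systems \cite{Morrey}. Part 3 is Proposition \ref{comparison}.

In the corollary, the implications $1\Rightarrow2\Rightarrow3$ are immediate. Condition 3 says that $S_1=S_0$. Then $S_j=S_0$ for all $j$, so $K=\emptyset$ and the maximizer is a classical solution. Any classical solution is weakly maximal, and so equals the maximizer.
\end{proof}

\subsection{$C^{1,\alpha}$-estimate and boundary regularity}

\begin{proof}[Proof of Theorem \ref{Boundary}]
The conditions are clearly necessary. Assume they hold. By Proposition \ref{elliptic} and Lemma \ref{higher}, near $z_0$ the system (\ref{Dirichlet}) is uniformly elliptic and $|D^2u|\leq C/\dist(\cdot,\partial\Omega)$. We now argue as in \cite[Section 4]{Li}.

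Flatten the boundary, and subtract a $C^2$ extension of $\phi$. Each component becomes a Lipschitz function $w$ on a half ball, vanishing on $\{x_n=0\}$. It satisfies $|D^2w|\leq C/x_n$, and $\sum a^{ij}\partial_i\partial_jw$ is bounded for some uniformly elliptic coefficients $a^{ij}$. For such functions, Krylov's estimate \cite[Theorem 9.31]{GT} gives $\gamma\in(0,1)$ such that the oscillation of $w/x_n$ is at most $Cr^\gamma$ on half balls of radius $r$ centred on the flat boundary near $z_0$. So $w/x_n$ has a $C^{0,\gamma}$ boundary value $c$.

Given $x$, let $\bar x$ be its projection to $\{x_n=0\}$. On the ball $B_{x_n/2}(x)$, the difference between $w$ and the linear function with gradient $c(\bar x)e_n$ is $O(x_n^{1+\gamma})$. Taylor's formula with step $\frac12x_n^{1+\gamma/2}$ gives
\[
|Dw(x)-c(\bar x)e_n|\leq Cx_n^{\gamma/2}.
\]
Let $t=|x-x'|\leq1/4$. If $\max(x_n,x_n')\geq t^{1/2}$, the bound on $D^2w$ gives $|Dw(x)-Dw(x')|\leq Ct^{1/2}$. Otherwise the last display gives $|Dw(x)-Dw(x')|\leq Ct^{\gamma/4}$.

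Thus $u$ is $C^{1,\gamma/4}$ up to the boundary, and the coefficients $g^{ij}$ are H\"older continuous. Local Schauder regularity at the boundary \cite[Section 6.4]{GT}, applied repeatedly to each component of (\ref{Dirichlet}), shows that $u$ is $C^{k,\alpha}$. It is spacelike up to the boundary by Proposition \ref{elliptic}.
\end{proof}

\subsection{The Plateau problem}

\begin{proof}[Proof of Theorem \ref{Plateau}]
Write $F=(\pi,\psi)$. Since $F$ is spacelike, $\pi:N\to\R^n$ is an immersion. It extends to a local diffeomorphism on a manifold $M$ obtained by attaching a collar to $N$. Take $\Omega=N\setminus\partial N$ and $\phi=\psi|_{\partial N}$. As $\psi$ is spacelike on $N$, we have $K=\emptyset$ and $\norm{D\phi}<1$. By Theorems \ref{Main} and \ref{Boundary}, the maximizer $u$ is smooth, spacelike and maximal on all of $N$. The maps $(\pi,(1-t)\psi+tu)$ form the required homotopy.

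Now let $F_t=(\pi_t,\psi_t)$ be any smooth homotopy of spacelike immersions, fixed on $\partial N$, with $F_0=F$. The vector fields $-(d\pi_t)^{-1}\partial_t\pi_t$ vanish on $\partial N$. They generate diffeomorphisms $\Phi_t$ of $N$ which fix $\partial N$ and satisfy $\pi_t\circ\Phi_t=\pi$. Hence $F_1\circ\Phi_1=(\pi,v)$ for some $v\in\C(\phi)$. By Theorem \ref{Uniqueness}, $\Vol(v)\leq\Vol(u)$, and $v=u$ if $F_1$ is maximal.
\end{proof}

\subsection{Two examples}

\begin{eg}\label{simplex}(\textbf{Failure of anti-peeling})
Let $n=m\geq2$, let $\Omega$ be the unit ball, and let $T$ be a closed $n$-simplex with vertices on $\partial\Omega$. Write $T=\bigcap_{j\geq1}B_j$ as an intersection of closed balls, and let $\Pi_j$ be the nearest point projection to $B_j$. The map $\Pi_j$ strictly decreases the distance between two distinct points unless both lie in $B_j$. So $\psi=\sum2^{-j}\Pi_j$ is the identity on $T$, and it strictly decreases the distance between any other two distinct points.

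Take $\phi=\psi|_{\partial\Omega}$. The only null segments joining boundary points are the edges of $T$. Each higher dimensional face is swept out by segments ending on faces of lower dimension, so $K=T\cap\Omega$. A generic segment crossing $T$ is a null segment of the maximizer which cannot be extended, and both its endpoints are interior points of $\Omega$.
\end{eg}

\begin{eg}\label{sqrt}(\textbf{Optimality of the stability estimate})
Let $n=m=2$, $\Omega=(-1,1)^2$ and $\phi_\delta=((1-\delta)x_1,|x_2|/2)$. The map $u_0=(x_1,|x_2|/2)$ is weakly maximal with $K=\Omega$, so it is the maximizer for $\delta=0$.

For $0<\delta<1$, put $s=\sqrt{2\delta-\delta^2}\geq\sqrt\delta$. Let $w$ be the classical scalar solution on $(-s,s)\times(-1,1)$ with boundary data $|x_2|/2$. Then
\[
u_\delta=\big((1-\delta)x_1,\,w(sx_1,x_2)\big),
\]
because the graph of this map is the image of the graph of $w$ under a linear isometric embedding $\R^{2,1}\to\R^{2,2}$. The maximum principle and the Lipschitz bound give $|x_2|/2\leq w\leq|x_2|/2+2s$.

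We claim that $w(0)\geq cs$ for an absolute constant $c>0$. We may assume $w(0)\leq s/4$. Then $|w-w(0)|\leq|x|/2$ on the boundary of the rectangle, where $|x|\geq s$. So the function
\[
\eta=s^2/4-|x|^2+2(w-w(0))^2
\]
is negative on the boundary. It is at most $Cs^2$ everywhere, and at least $s^2/8$ on $B_{s/4}$. Proposition \ref{interior} and Lemma \ref{higher} give $|D^2w|\leq C/s$ on $B_{s/8}$. For $0<t<s/8$ we deduce
\[
w(0)\geq\tfrac12\big(w(0,t)+w(0,-t)\big)-Ct^2/s\geq t/2-Ct^2/s.
\]
Taking $t$ to be a small multiple of $s$ proves the claim. Thus $|u_\delta(0)-u_0(0)|\geq c\sqrt\delta$, although $\max|\phi_\delta-\phi_0|=\delta$.
\end{eg}

\end{document}
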